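\documentclass{amsart}
\usepackage{amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cG}{\mathcal G}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The non-local Plateau problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{\bf Introduction}

This paper solves the Plateau problem for the fractional area of oriented
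hypersurfaces. Given a closed submanifold $\Gamma\subset\R^n$ of codimension
two, we find a hypersurface of least fractional area bounded by $\Gamma$, and
we show that it is regular at every point of $\Gamma$.

The fractional perimeter of a set integrates the kernel $|x-y|^{-n-s}$,
$0<s<1$, over the pairs of points separated by its boundary. The regularity
theory of its minimizers is due to Caffarelli, Roquejoffre and Savin
\cite{CRS}. In that theory one prescribes the whole set outside a domain, and
minimizers may jump at the boundary of the domain, even for smooth data (see
\cite{DSV1,DSV2}).

A film spanning a wire does not separate space. To measure it, Paroni,
Podio-Guidugli and Seguin \cite{PPS} replaced separation by the crossing of
segments. If $N(x,y)$ counts the crossings of $[x,y]$ with the film, the area is
a localized version of
$$\frac12\iint\frac{|N(x,y)|}{|x-y|^{n+s}}\,dxdy.$$
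In \cite{PPS} crossings are counted modulo two. For oriented films one counts
them with signs. Both choices give back the fractional perimeter when the film
bounds a set.

The corresponding Plateau problem was proposed by Mihaila and Seguin \cite{MS}.
Onoue \cite{O} described the shape of critical points for special boundaries,
assuming that they are $C^{1,\alpha}$ manifolds with boundary. To our
knowledge, neither existence nor regularity of minimizers was known.

We prove that oriented minimizers exist and have no singularities near
$\Gamma$, for all $n\ge3$, all $s\in(0,1)$ and all smooth $\Gamma$. In
particular there is no analogue of the boundary jumps mentioned above. This is
the non-local counterpart of the theorem of Hardt and Simon \cite{HS}. It is
more rigid in one respect: where the minimizer continues across $\Gamma$, it
must be flat. For the modulo two area we deduce boundary regularity when
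$\Gamma$ lies on a strictly convex surface, which is the setting of Allard's
theorem \cite{A}.

The main difficulty is that $\Gamma$ casts a shadow. The function $N(x,\cdot)$
jumps across the cone over $\Gamma$ with vertex $x$, and this cone moves with
$x$. We have no monotonicity formula at boundary points. We work instead with
the angle around $\Gamma$, which also plays a role in \cite{H,HS}, on a covering
space of $\R^n\setminus\Gamma$ (compare Brakke \cite{B}).

The proof is divided as follows:

a) existence of minimizers

b) reduction to a minimizing set in the covering space

c) barriers, which show that a minimizer winds finitely often around $\Gamma$

d) a Harnack inequality for the angle, and the tangent cones on $\Gamma$

e) $C^{1,\alpha}$ regularity at points with one sheet

f) a Hopf lemma, and flatness at points with several sheets.

\section{\bf Setting, notation and main result}

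Let $n\ge3$ and $0<s<1$. Let $\Gamma\subset\R^n$ be a compact, oriented, smooth
embedded submanifold of dimension $n-2$ without boundary. It may be knotted or
disconnected. It is classical that $\Gamma$ bounds a compact, oriented, smooth
embedded hypersurface (a Seifert hypersurface). We fix one and call it $T_0$.
For a.e.\ $(x,y)$, let $N_0(x,y)$ be the algebraic intersection number of the
segment from $x$ to $y$ with $T_0$. Crossings in the direction of the normal
count positively.

\begin{defn}
A \emph{spanning chain} is a current $T=T_0-\p[\![u]\!]$, where
$u\in L^1(\R^n;\Z)$ has compact support and $[\![u]\!]$ is the $n$-current with
density $u$. Its intersection number is
$$N_T(x,y)=N_0(x,y)+u(y)-u(x).$$
\end{defn}

These are the compactly supported integral flat chains with boundary $\Gamma$,
so the class does not depend on $T_0$.

\begin{defn}
For a closed ball $\Omega$, let $Q_\Omega$ be the set of pairs with at least one
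point in $\Omega$, and set
$$\cJ_\Omega(T)=\frac12\iint_{Q_\Omega}\frac{|N_T(x,y)|}{|x-y|^{n+s}}\,dxdy.$$
We call $T$ a \emph{minimizer} if, for every $\Omega$, $\cJ_\Omega(T)$ is finite
and does not decrease when $u$ is modified inside $\Omega$.
\end{defn}

\begin{thm}\label{main}{\bf Main theorem}

a) Minimizers exist, and each of them is supported in the convex hull of
$\Gamma$.

Moreover, there is $\alpha=\alpha(n,s)>0$ such that every minimizer $T$ has the
following properties.

b) There is a compact set $\Sigma$, disjoint from $\Gamma$ and of Hausdorff
dimension at most $n-3$, such that $\spt T\setminus(\Gamma\cup\Sigma)$ is an
embedded $C^{1,\alpha}$ hypersurface.

c) Every point of $\Gamma$ has a neighborhood in which either

\quad (i) $T$ is an embedded $C^{1,\alpha}$ hypersurface with boundary $\Gamma$,
with multiplicity one, or

\quad (ii) $\Gamma$ lies in a hyperplane, and $T$ is this hyperplane with
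multiplicities $k+1$ and $k$ on the two sides of $\Gamma$, for some $k\ge1$.
\end{thm}

{\it Remarks.} Case (ii) occurs when $\Gamma$ consists of two concentric, equally
oriented spheres in a hyperplane, since by a) the minimizer lies in that
hyperplane. If no open piece of $\Gamma$ lies in a hyperplane, then (i) holds
everywhere. The bound $n-3$ is inherited from the interior theory of the
fractional perimeter. We do not try to optimize it, nor the exponent $\alpha$.

\medskip

The area of \cite{PPS} is obtained, up to a constant, by taking $u$ with values
in $\{0,1\}$ and replacing $|N_T|$ by the parity of $N_T$. We call its minimizers
\emph{minimizers modulo two}.

\begin{cor}\label{mod2}
Assume that $\Gamma$ lies on the boundary of a bounded, smooth, strictly convex
domain. Then minimizers modulo two exist. They satisfy b), and they satisfy (i)
at every point of $\Gamma$.
\end{cor}

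We write $\cC A$ for the complement of $A$. Inclusions between measurable sets
are understood up to null sets. The boundary $\p A$ consists of the points all of
whose neighborhoods meet both $A$ and $\cC A$ in positive measure. Constants
depending only on $n,s$ are called universal and denoted by $c$, $C$. We write
$C_\Gamma$, $C_T$ when they also depend on $\Gamma$ or on $T$.

\section{\bf Existence of minimizers}

Here we prove part a) of Theorem \ref{main}. For $A,B\subset\R^n$ set
$$L_0(A,B)=\int_A\int_B|x-y|^{-n-s}\,dydx.$$

\begin{lem}\label{hull}{\bf Convex hull property}

Let $T_0\subset\Omega$, and assume that $T$ has finite energy and minimizes
$\cJ_\Omega$ among chains with $u=0$ outside $\Omega$. Then $\spt T$ lies in the
convex hull of $\Gamma$.
\end{lem}

\begin{proof}
Let $H$ be an open half-space whose closure misses $\Gamma$, say $H=\{x_n>0\}$.
For bounded $A\subset H$ we have
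\begin{equation}\label{half}
L_0(A,H\setminus A)=L_0(A,\cC H)
+2\int_A\int_{(H\setminus A)\cap\{y_n<x_n\}}\frac{dydx}{|x-y|^{n+s}}.
\end{equation}
Indeed, the kernel $\sign(y_n-x_n)|x-y|^{-n-s}\chi_{\{|x-y|>t\}}$ has integral
zero over $A\times\R^n$ and over $A\times A$, hence over $A\times\cC A$. We
rearrange and let $t\to0$. The last term in \eqref{half} is positive if $|A|>0$.

For $x,y\in H$ we can write $N_0(x,y)=v(x)-v(y)$, where $v$ is integer valued and
vanishes on the connected set $H\setminus\Omega$. Then $N_T(x,y)=f(y)-f(x)$ with
$f=u-v$. Let $T'$ be obtained by replacing $u$ with $v$ in $H$. Then $N_{T'}=0$
on $H\times H$, and $|N_{T'}|\le|N_T|+|f(x)|$ on $H\times\cC H$. With
$A_j=\{x\in H:|f|\ge j\}$ this gives
$$\cJ_\Omega(T')+\sum_{j\ge1}L_0(A_j,H\setminus A_j)
\le\cJ_\Omega(T)+\sum_{j\ge1}L_0(A_j,\cC H).$$
The sum on the left is at most $\cJ_\Omega(T)<\infty$. By \eqref{half} and
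minimality, all the $A_j$ are null. Thus $T$ vanishes in $H$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} a)]
By the area formula,
$$\int_\Omega|N_0(x,x+h)|\,dx\le\cH^{n-1}(T_0)\min\{|h|,\operatorname{diam}\Omega\},$$
so $\cJ_\Omega(T_0)<\infty$. Fix $\Omega\supset T_0$ and minimize $\cJ_\Omega$
among chains with $u=0$ outside $\Omega$. Since
$|u(x)-u(y)|\le|N_T|+|N_0|$, a minimizing sequence is bounded in $W^{s,1}$, hence
precompact in $L^1$. By Fatou's lemma the minimum is attained by some
$T_\Omega$.

If $\Omega'\supset\Omega$, then $T_{\Omega'}$ is supported in $\Omega$ by Lemma
\ref{hull}. Its function $u$ is therefore constant, hence zero, outside
$\Omega$. It follows that $T_\Omega$ also minimizes in $\Omega'$, so it is a
minimizer. Finally, Lemma \ref{hull} applies to any minimizer once $\Omega$ is
large.
\end{proof}

\section{\bf The covering space and interior estimates}

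From now on $T$ is a minimizer. Cut $\R^n\setminus\Gamma$ along $T_0$ and glue
copies indexed by $\Z$, so that a positive crossing of $T_0$ leads from copy $j$
to copy $j+1$. We obtain a covering space $X$ of $\R^n\setminus\Gamma$, which
carries the lifted Lebesgue measure. Let $\bar x$ be the projection of $x\in X$,
let $U_0(x)$ be the index of its copy, and let $\tau$ be the deck transformation
that raises the index by one. We abbreviate $|\bar x-\bar y|$ to $|x-y|$.

We say that $y$ is \emph{visible} from $x$, and write $y\in V(x)$, if the segment
$[\bar x,\bar y]$ misses $\Gamma$ and its lift starting at $x$ ends at $y$. This
relation is symmetric, open and invariant under $\tau$. The set $V(x)$ projects
bijectively onto the complement of the \emph{shadow}
$$S_x=\{\bar x+\lambda(\zeta-\bar x):\ \zeta\in\Gamma,\ \lambda\ge1\},$$
which is a null set. Define
$$K(x,y)=\frac{\chi_{V(x)}(y)}{|x-y|^{n+s}},\qquad L(A,B)=\int_A\int_BK\,dydx.$$

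Let $U(x)=U_0(x)+u(\bar x)$. Then $N_T(\bar x,\bar y)=U(y)-U(x)$ for $y\in V(x)$.
The chain $T$ is described by the single set
$$E=\{U\le0\}\subset X,$$
because $\tau^jE=\{U\le j\}$. In particular $E\subset\tau E$.

\begin{prop}\label{subsol}
If $A\subset E$ has finite measure and bounded projection, then $L(A,\cC E)$ is
finite and
\begin{equation}\label{sub}
L(A,\cC E)\le L(A,E\setminus A).
\end{equation}
The same holds with $E$ replaced by any $\tau^jE$ or its complement.
\end{prop}

\begin{proof}
Let $\Omega$ contain the projection of $A$. For $G\subset X$, let
$\operatorname{Per}(G)$ be the integral of $K$ over the pairs in $G\times\cC G$
that project into $Q_\Omega$. Thus
$$\operatorname{Per}(G)=\frac12\iint_{Q_\Omega}
\sum_{j\in\Z}\frac{|\chi_G(\tau^jx)-\chi_G(\tau^jy)|}{|x-y|^{n+s}}\,d\bar xd\bar y,$$
where $x$ is any lift of $\bar x$ and $y\in V(x)$. For $G=E$ the numerators add
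up to $|U(y)-U(x)|$. For $G=E\setminus A$, by the triangle inequality, they add
up to at least $|N_{T'}|$, where $T'$ corresponds to
$u+\sum_j\chi_A\circ\tau^j$. Hence
$$\operatorname{Per}(E)=\cJ_\Omega(T)\le\cJ_\Omega(T')\le\operatorname{Per}(E\setminus A),$$
which gives \eqref{sub}. The other cases are identical.
\end{proof}

We use the following known facts on almost minimal sets.

\begin{thm}\label{known}
Let $G\subset\R^n$. Assume that
$L_0(A,\cC G)\le L_0(A,G\setminus A)+\Lambda|A|$ for all $A\subset G\cap B_1$, and
that the same holds for $\cC G$. There are positive $c,C,\gamma$, depending only
on $n,s,\Lambda$, such that:

1) if $x\in\p G$ and $B_t(x)\subset B_1$, then $G$ and $\cC G$ both have measure at
least $ct^n$ in $B_t(x)$;

2) if $0\in\p G$ and $\p G\cap B_1\subset\{|x_n|\le c\}$, then $\p G\cap B_{1/2}$
is a graph in the $x_n$ direction with $C^{1,\gamma}$ norm at most $C$;

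3) $\p G\cap B_1$ is a $C^{1,\gamma}$ hypersurface outside a relatively closed set
of Hausdorff dimension at most $n-3$.
\end{thm}

With $n-2$ in 3), these results were proved in \cite{CRS} for $\Lambda=0$, and in
general in \cite[Proposition 4.1, Theorems 1.1 and 1.2]{CG}. See also
\cite[Section 3]{F} for 1) and 2). The improvement to $n-3$ comes from the
classification of planar cones in \cite{SV1}; see \cite[Section 3]{CN}. Points
outside the exceptional set in 3) are called \emph{regular}.

Let $x\in X$ and $r=\dist(\bar x,\Gamma)$. The ball $B_r(\bar x)$ lifts to a ball
$B_r(x)\subset X$ whose points are mutually visible. For $x'\in B_{r/2}(x)$, the
integral of $K(x',\cdot)$ outside $B_r(x)$ is at most $Cr^{-s}$. By Proposition
\ref{subsol}, \emph{Theorem \ref{known} applies to each $\tau^jE$ in
$B_{r/2}(x)$, after rescaling, with a universal $\Lambda$.}

A first consequence is that $U$ is locally bounded on $X$. Indeed, $U$ is
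integrable on $B_r(x)$, so $\{U>j\}$ and $\{U\le-j\}$ have small measure there
for large $j$. By 1) they are then null in $B_{r/4}(x)$. It follows that
$\spt T\setminus\Gamma$ is the projection of $\p E$.

\section{\bf Barriers along the boundary}

For $z\in\Gamma$, let $e_1(z)$ and $e_2(z)$ be the inner conormal and the normal of
$T_0$. We use tubular coordinates
$$\Phi(z,w)=z+w_1e_1(z)+w_2e_2(z),\qquad w=w_1+iw_2=re^{i\theta},\quad r<\rho_0.$$
We take $\rho_0$ so small that $\Phi$ is $2$-bi-Lipschitz, its Jacobian $J$ lies in
$[1/2,2]$, and $3/4\le|\nabla\operatorname{Im}(e^{it}w)|\le5/4$ for all real $t$.
We also require that $\cH^{n-2}(\Gamma\cap B_R(z))$ be comparable to $R^{n-2}$,
with universal constants, for $R\le100\rho_0$.

The part $Y$ of $X$ over the tube has coordinates
$(z,r,\theta)\in\Gamma\times(0,\rho_0)\times\R$. There $\tau$ adds $2\pi$ to
$\theta$, and $U_0-\theta/2\pi$ is bounded. We write
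$$p=(z,r),\qquad dp=dr\,d\cH^{n-2}(z),\qquad d\mu=r\,dp,\qquad dx=J\,d\mu\,d\theta,$$
and $D_\rho(z)=\{x\in Y:|\bar x-z|<\rho\}$. Distances $|p-p'|$ are those of
$\R^n\times\R$.

The goal of this section is the following bound.

\begin{thm}\label{wind}{\bf Finite winding}

The function $\theta$ is bounded above on $E\cap Y$ and bounded below on
$\cC E\cap Y$.
\end{thm}

When $\Gamma$ is flat, the sets $\{\theta<t\}$ look like half-spaces from each of
their boundary points. Our barriers are small deformations of these sets. Fix a
smooth $\psi_0:\R^n\to[0,1]$ supported in $B_{1/2}$ and equal to $1$ on $B_{1/4}$.
For $z_0\in\Gamma$, $\rho\le\rho_0/4$ and $0\le\delta\le\delta_0$, with $\delta_0$
small and universal, set
$$\psi(x)=\psi_0\Big(\frac{\bar x-z_0}{\rho}\Big),\qquad h=\theta+\delta\psi.$$

\begin{lem}\label{barrier}
Let $x\in Y$ with $r(x)<\rho_0/2$. For every $t>0$,
\begin{equation}\label{curv}
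\Big|\int_{\{t<|x-y|<\rho_0/2\}}\sign(h(y)-h(x))K(x,y)\,dy\Big|
\le C\delta\rho^{-s}+C_\Gamma.
\end{equation}
Moreover, a point $y\in Y$ with $|x-y|<\rho_0/2$ is visible from $x$ if
\begin{equation}\label{vis1}
|\theta(y)-\theta(x)|<\pi,\qquad r(y)\,|\sin(\theta(y)-\theta(x))|>C_\Gamma|x-y|^2.
\end{equation}
\end{lem}

\begin{proof}
The function
$$q=r\sin(h-h(x))=\operatorname{Im}\big(e^{i(\delta\psi-h(x))}w\big)$$
is smooth on the tube in $\R^n$, and it vanishes on $\Gamma$ and at $\bar x$.
Since $|w|\le\rho$ on the support of $\psi$, we have $|\nabla q|\ge1/2$, and
$\nabla q$ oscillates on $B_\ell(\bar x)$ by at most
$$\omega(\ell)=C_\Gamma\ell+C\delta\min\{1,\ell/\rho\}.$$

Let $\ell=|x-y|$ and suppose that
$|\nabla q(\bar x)\cdot(\bar y-\bar x)|>\ell\omega(\ell)$. Then $q$ is strictly
monotone on $[\bar x,\bar y]$. The segment therefore misses $\Gamma$, and along its
lift $h-h(x)$ stays in $(0,\pi)$ or in $(-\pi,0)$. Its sign is that of
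$\nabla q(\bar x)\cdot(\bar y-\bar x)$, which is odd in $\bar y-\bar x$. So these
points contribute zero to \eqref{curv}. The remaining directions have measure at
most $C\omega(\ell)$, and they contribute at most
$C\int_0^{\rho_0}\omega(\ell)\ell^{-1-s}d\ell$. This proves \eqref{curv}.

For $\delta=0$, condition \eqref{vis1} with a suitable constant gives
$|q(\bar y)|>2\ell\omega(\ell)$, so the argument above applies. The lift ends at
the only point over $\bar y$ with $|\theta-\theta(x)|<\pi$, which is $y$.
\end{proof}

Since $X$ is not complete, a barrier need not have a first contact point with
$\p E$. We compare by integration instead, using the calibration of Cabr\'e
\cite{C} and Pagliari \cite{P}.

\begin{lem}\label{compare}
Let $A\subset E\cap Y\cap\{r<\rho_0/2\}$ with $0<|A|<\infty$. For $x\in A$ set
$$I_1(x)=\int_{\cC E\cap\{h<h(x)\}}K(x,y)\,dy,\qquad
I_2(x)=\int_{(E\setminus A)\cap\{h\ge h(x)\}}K(x,y)\,dy,$$
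both integrals being restricted to $|x-y|<\rho_0/2$. Then
$$\inf_AI_1\le\sup_AI_2+C\delta\rho^{-s}+C_\Gamma.$$
\end{lem}

\begin{proof}
For $x\in A$ we have, on $Y\setminus A$,
$$\chi_{\cC E}-\chi_{E\setminus A}\ge\sign(h-h(x))
+2\chi_{\cC E\cap\{h<h(x)\}}-2\chi_{(E\setminus A)\cap\{h\ge h(x)\}}.$$
Integrate against $K$ over $x\in A$, $y\notin A$, $t<|x-y|<\rho_0/2$. In the first
term on the right we may include the points $y\in A$, by antisymmetry, and then
apply \eqref{curv}. As $t\to0$, the limit of the left side is at most
$C_\Gamma|A|$ by \eqref{sub}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{wind}]
Fix a small $\rho$. Since $U$ is locally bounded, $u$ is bounded on
$\{\rho\le r<\rho_0\}$. So there is $M>0$ with $\theta\le M-\pi$ on
$E\cap Y\cap\{r\ge\rho\}$. The set $A=E\cap Y\cap\{\theta>M\}$ lies in
$\{r<\rho\}$. It has at most $|u(\bar x)|+C_\Gamma$ points over each $\bar x$, so
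$|A|<\infty$.

Suppose $|A|>0$ and use Lemma \ref{compare} with $\delta=0$. Then $I_2=0$. For
$x\in A$, the points $y$ with
$$|z(y)-z(x)|<\rho,\qquad\rho<r(y)<2\rho,\qquad\pi/4<\theta(x)-\theta(y)<3\pi/4$$
lie in $\cC E$, and they are visible by \eqref{vis1}. Hence $I_1\ge c\rho^{-s}$, a
contradiction for small $\rho$. The second bound follows in the same way, with
$(E,\theta)$ replaced by $(\cC E,-\theta)$.
\end{proof}

All the estimates below for $(E,\theta)$ likewise hold for $(\cC E,-\theta)$.

\section{\bf Harnack inequality and tangent cones}

The next estimate lowers the top of $E$ whenever $E$ fails to fill the half-turn
below it. As in the Harnack inequality of \cite[Section 6]{CRS}, we need
information at all larger scales.

\begin{thm}\label{harnack}{\bf Harnack inequality for the angle}

Let $z_0\in\Gamma$ and $\rho\le\rho_0/4$. Let $M_j\ge M_0$, $j\ge0$, be a bounded
sequence with $\theta\le M_j$ on $E\cap D_{4^j\rho}(z_0)$. Set
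$$a=\rho^{-n}\big|\cC E\cap D_\rho(z_0)\cap\{M_0-\pi<\theta<M_0\}\big|,\qquad
b=\sum_{j\ge1}4^{-js}(M_j-M_0).$$
Then
$$\theta\le M_0-ca+b+C_\Gamma\rho^s\quad\text{on }E\cap D_{\rho/4}(z_0).$$
\end{thm}

\begin{proof}
For $0<\delta\le\delta_0$ let $A=E\cap D_\rho\cap\{h>M_0\}$, and suppose $|A|>0$.
We have $A\subset D_{\rho/2}\cap\{M_0-\delta<\theta\le M_0\}$. Fix $x\in A$.

A point $y\in E\setminus A$ with $h(y)\ge h(x)$ lies outside $D_\rho$ and has
$\theta(y)>M_0$. Such points fill a volume at most $C(4^j\rho)^n(M_j-M_0)$ in
$D_{4^j\rho}\setminus D_{4^{j-1}\rho}$. Thus $I_2(x)\le Cb\rho^{-s}$.

A point $y\in\cC E\cap D_\rho$ with $M_0-\pi<\theta(y)<M_0-\delta$ satisfies
$h(y)<h(x)$ and $0<\theta(x)-\theta(y)<\pi$. By \eqref{vis1} such points are
visible, except for a set of measure $C_\Gamma\rho^{n+1}$. Thus
$$I_1(x)\ge2^{-n-s}\rho^{-s}(a-C\delta-C_\Gamma\rho).$$

Lemma \ref{compare} now gives $a\le C_1(\delta+b+C_\Gamma\rho^s)$, with $C_1$
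universal. Since $a\le C$, we can choose a universal $c<1/C_1$ with
$ca\le\delta_0$. Put $\delta=ca-b-C_\Gamma\rho^s$. If $\delta\le0$ there is nothing
to prove. Otherwise the last inequality fails for this $\delta$, so $|A|=0$.
Since $\psi=1$ on $D_{\rho/4}$, this is the claim.
\end{proof}

For $z_0\in\Gamma$ define
$$M(\rho)=\operatorname*{ess\,sup}_{E\cap D_\rho(z_0)}\theta,\qquad
m(\rho)=\operatorname*{ess\,inf}_{\cC E\cap D_\rho(z_0)}\theta.$$
Clearly $m\le M$. Both functions are monotone, and they are bounded by Theorem
\ref{wind}. Let $\theta^+\ge\theta^-$ be the limits of $M$ and $m$ as $\rho\to0$.

\begin{thm}\label{cone}{\bf Tangent cones}

As $\rho\to0$,
\begin{equation}\label{dens}
\begin{split}
|\cC E\cap D_\rho(z_0)\cap\{\theta^+-\pi<\theta<\theta^+\}|&=o(\rho^n),\\
|E\cap D_\rho(z_0)\cap\{\theta^-<\theta<\theta^-+\pi\}|&=o(\rho^n).
\end{split}
\end{equation}
Moreover $\theta^+-\theta^-=2\pi k$ for an integer $k=k(z_0)\ge0$.
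\end{thm}

\begin{proof}
Apply Theorem \ref{harnack} with $M_j=M(4^j\rho)$. As $\rho\to0$, both $b$ and
$M(\rho)-M(\rho/4)$ tend to zero, and hence so does $a$. This proves the first
line of \eqref{dens}. The second is symmetric.

Write $\theta^+-\theta^-=2\pi k+t$ with $k\ge0$ and $0\le t<2\pi$. Since
$\tau^{-k}E\subset E$, the set $\cC E$ has density zero at $z_0$ in the wedge
$t-\pi<\theta-\theta^-<t$. The set $E$ has density zero in the wedge
$0<\theta-\theta^-<\pi$. These wedges cannot overlap, so $t=0$.
\end{proof}

We also need to know that $\p E$ is a graph wherever its angle is almost
extremal.

\begin{lem}\label{graph}
There is a small universal $\eps_0>0$ with the following property. Assume
$\theta\le M$ on $E\cap D_R(z_0)$. If $x\in\p E$, $\theta(x)\ge M-\eps_0$, and
$\bar x$ is close enough to $z_0$, then $x$ is regular. With $r=r(x)$, we have
$E=\{\theta<g(p)\}$ in $B_{cr}(x)$, and
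$$r|\nabla g|+r^{1+\gamma}[\nabla g]_{C^\gamma}\le C.$$
\end{lem}

\begin{proof}
Apply Theorem \ref{harnack} at $z(x)$ with $\rho=8r$. Take $M_j=M$ as long as
$4^j\rho\le R/2$, and use Theorem \ref{wind} for larger $j$. Since
$x\in D_{\rho/4}(z(x))$, we get $ca\le\eps_0+o(1)$, where $o(1)\to0$ as
$\bar x\to z_0$.

On $B_{r/2}(x)$ we have $|\theta-\theta(x)|<1$. So in this ball $E$ differs from
$\{\theta<\theta(x)\}$ by a set of measure at most $(C\eps_0+o(1))r^n$. The same
is true with $\{\theta<\theta(x)\}$ replaced by its tangent half-space at $x$. By
part 1) of Theorem \ref{known}, $\p E\cap B_{r/4}(x)$ is as flat as we wish if
$\eps_0$ is small. By part 2) it is a $C^{1,\gamma}$ graph in $B_{r/8}(x)$, and
by interpolation its slope is small. The vector $\p_\theta$ is almost normal to
it at $x$, so the implicit function theorem gives the claim.
\end{proof}

\section{\bf Points with one sheet}

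\begin{thm}\label{one}
If $k(z_0)=0$, then (i) of Theorem \ref{main} holds near $z_0$.
\end{thm}

\begin{proof}
{\it Step 1: decay of the oscillation.} Choose $R$ with $M(2R)-m(2R)\le1$, and
let $z\in\Gamma\cap B_R(z_0)$. Set $t_i=4^{-i}t_0$, where $t_0\ll R$ does not
depend on $z$. For a small universal $\beta\in(0,s)$ we construct nested
intervals $[m_i,M_i]$ of length $4^{-i\beta}$ such that
$$\theta\le M_i\ \text{ on }E\cap D_{t_i}(z),\qquad
\theta\ge m_i\ \text{ on }\cC E\cap D_{t_i}(z).$$
We start with $[m_0,M_0]\supset[m(2R),M(2R)]$, which is valid on all of $D_R(z)$.

Suppose the intervals are constructed up to index $i$. The set
$D_{t_i}(z)\cap\{m_i<\theta<M_i\}$ has measure at least $c4^{-i\beta}t_i^n$. By
symmetry we may assume that half of it lies in $\cC E$. We apply Theorem
\ref{harnack} at scale $t_i$. At scale $4^jt_i$, $j\le i$, we use
$$M_{i-j}-M_i\le4^{-i\beta}(4^{j\beta}-1).$$
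At larger scales we use $M_0$ up to radius $R$, and Theorem \ref{wind} beyond
it. On $E\cap D_{t_{i+1}}(z)$ we find
$$\theta\le M_i-4^{-i\beta}\Big(c-\sum_{j\ge1}4^{-js}(4^{j\beta}-1)\Big)
+C_T(t_i/R)^s.$$
For $\beta$ small, and then $t_0/R$ small, the right side is at most
$m_i+4^{-(i+1)\beta}$. This completes the induction.

Let $\vartheta(z)$ be the common point of the intervals. We have shown that
\begin{equation}\label{holder}
|\theta(x)-\vartheta(z)|\le C_T|\bar x-z|^\beta\quad\text{on }\p E\cap D_{t_0}(z),
\end{equation}
where the constant may also depend on $z_0$.

\medskip

{\it Step 2: the gradient.} Since $\theta^+=\theta^-$, Lemma \ref{graph} applies
at all points of $\p E$ near $z_0$. Each line $p=\text{const}$ meets $\p E$, and
at every intersection it passes from $E$ to $\cC E$. So it meets $\p E$ exactly
once, and $E=\{\theta<g(p)\}$ near $z_0$. Thus $T$ is the projection of this
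graph, with multiplicity one.

By \eqref{holder}, $\vartheta\in C^\beta$. On the ball of radius $cr$ about
$(z,r)$, rescaled to unit size, $g-\vartheta(z)$ is bounded by $C_Tr^\beta$ and is
bounded in $C^{1,\gamma}$. By interpolation its $C^{1,\gamma/2}$ norm is at most
$C_Tr^\alpha$, where $\alpha=\beta\gamma/(2+2\gamma)$. Scaling back, $g$ and
$r\nabla g$ are uniformly $C^\alpha$ on these balls, and they are within
$C_Tr^\alpha$ of $\vartheta(z)$ and $0$ respectively. Hence they are $C^\alpha$ up
to $r=0$. Since
$$\p_r(re^{ig})=e^{ig}(1+ir\p_rg),\qquad\nabla_z(re^{ig})=ie^{ig}\,r\nabla_zg,$$
the map $(z,r)\mapsto\Phi(z,re^{ig})$ is a $C^{1,\alpha}$ embedding up to $r=0$.
\end{proof}

\section{\bf A Hopf lemma}

In this section $k\ge1$ and $F=\tau^kE\supset E$. We prove that $\p E$ and $\p F$
separate as soon as a piece of $F\setminus E$ is visible. In the interior the
statement is the following.

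\begin{thm}\label{smp}{\bf Strict maximum principle}

If $x$ is a regular point of both $\p E$ and $\p F$, then
$|V(x)\cap(F\setminus E)|=0$.
\end{thm}

For the boundary version, let $k=k(z_0)\ge1$ and subtract a constant from
$\theta$ so that $\theta^+=0$. Put $\eps=\eps_0/4$. Over a small patch
$$P=\{(z,r):|z-z_0|<R_0,\ 0<r<R_0\}$$
we have $\theta\le\eps$ on $E$ and $\theta\ge-\eps$ on $\cC F$. Lemma \ref{graph}
applies to $\p E\cap\{\theta\ge-3\eps\}$ and to $\p F\cap\{\theta\le3\eps\}$. As in
the previous section, each line $p=\text{const}$ meets each of these sets at most
once. So there are functions
$$g_1:P\to[-3\eps,\eps],\qquad g_2:P\to[-\eps,3\eps]$$
such that, over $P$,
$$E\cap\{\theta>-3\eps\}=\{-3\eps<\theta<g_1\},\qquad
\cC F\cap\{\theta<3\eps\}=\{g_2<\theta<3\eps\}.$$
Since $E\subset F$, we have $d:=g_2-g_1\ge0$. The $g_i$ are bounded and locally
Lipschitz, with $r|\nabla g_i|\le C$. Hence they satisfy
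\begin{equation}\label{lip}
(r+r')\,|g(p)-g(p')|\le C|p-p'|,\qquad p,p'\in P.
\end{equation}

\begin{thm}\label{hopf}{\bf Hopf lemma}

We have $d(z_0,r)=0$ for all small $r$.
\end{thm}

The idea is that $d$ is, up to lower order terms, a supersolution for the
symmetric form $\iint(\vp(p)-\vp(p'))^2|p-p'|^{-n-s}d\mu d\mu'$, with no boundary
condition on $r=0$. A visible piece of $F\setminus E$ acts as a positive source.
De Giorgi's iteration then keeps $d$ away from zero up to $r=0$, which
\eqref{dens} forbids.

We first record a second test for visibility. For $x,y$ over $P$,
\begin{equation}\label{vis2}
|\theta(x)|,|\theta(y)|\le1,\quad\max\{r(x),r(y)\}\ge C_\Gamma|x-y|^2
\quad\Longrightarrow\quad y\in V(x).
\end{equation}
Indeed, at $(1-\lambda)\bar x+\lambda\bar y$ the function $\operatorname{Re}w$
differs from its linear interpolation by $O(\lambda(1-\lambda)|x-y|^2)$, so it
stays positive on the segment.

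Assume, for a contradiction, that $d(z_0,r_1)>0$ with $r_1$ small. By
\eqref{vis2}, after shrinking $P$ we have a compact set $Z\subset F\setminus E$ of
positive measure, with no point over $P$, which is visible from all points over
$P$ with $|\theta|\le1$. For the rest of the section, constants may depend on
$T$, $P$ and $Z$.

Call $p,p'\in P$ \emph{close} if $|p-p'|^2\le c_0\max\{r,r'\}$. For $c_0$ and $P$
small, points with $|\theta|\le1$ over a close pair are mutually visible, by
\eqref{vis2}. Let $K'$ be the restriction of $K$ to points over close pairs, and
let $K''=K-K'$. Define $L'$ and $L''$ accordingly. Let $P'\subset P$ be a much
smaller patch of the same form. If $x$ lies over $(z,r)\in P'$, then
$K''(x,y)=0$ for $|x-y|\le c_1\sqrt r$. Set
$$f(x)=\text{p.v.}\!\int\sign(\theta(y)-\theta(x))K'(x,y)\,dy
+\int(\chi_{\cC F}-\chi_F)(y)K''(x,y)\,dy.$$
The following lemma controls the motion of the shadow.

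\begin{lem}\label{shadow}
For $p\in P'$, the function $f(p,\cdot)$ and its Lipschitz constant on $[-1,1]$
are bounded by $Cr^{-s/2}$. The truncated integrals defining $f$ obey the same
bound.
\end{lem}

\begin{proof}
Let $x_t=(p,t)$, $\ell=|x_t-y|$ and $\rho=c_1\sqrt r$. Note that $r\le C\rho$.

Consider first the region $\ell\le\rho$. On almost every lifted ray from $x_t$,
the function $\sign(\theta-t)$ starts with a value that is odd in the direction,
and it jumps by $\pm2$ where the ray crosses $\{\theta=t\}$. All points of
$\{\theta=t,\ \ell\le\rho\}$ are visible. By the area formula for the radial
projection, this region contributes
$$\frac2s\int_{\{\theta=t\}}(\ell^{-s}-\rho^{-s})_+\,
\frac{(\bar y-\bar x_t)\cdot\mathbf n(y)}{\ell^n}\,d\cH^{n-1}(y),$$
where $\mathbf n$ is the normal pointing towards larger $\theta$. Truncation only
decreases the first factor. Parametrize by $\bar y=\Phi(z',r'e^{it})$, which is
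smooth in $(p',t)$ up to $r'=0$. Then $\ell$ is comparable to $|p-p'|$ and
$|\p_t\ell|\le C\ell$. Both $(\bar y-\bar x_t)\cdot\mathbf n$ and its
$t$-derivative are $O(|p-p'|^2)$. So this contribution and its Lipschitz constant
are at most $C\int|p-p'|^{2-n-s}dp'\le C$.

The region $\ell>\rho$ contributes at most $C\rho^{-s}$. When $t$ varies over an
interval of length $\Delta$, this contribution changes for three reasons.

First, the function $|\cdot|^{-n-s}\chi_{\{|\cdot|>\rho\}}$ is translated by at
most $r\Delta$. Its total variation is $C\rho^{-1-s}$, so the change is at most
$C\Delta\rho^{-s}$.

Second, $\sign(\theta(y)-t)$ changes on a wedge of opening $\Delta$. This costs at
most $C\Delta\int r'(\rho+|p-p'|)^{-n-s}dp'\le C\Delta\rho^{-s}$.

Third, the visible lift of $\bar y$ may change. This happens only if
$\bar y\in S_{x_t}$ for some $t$ in the interval, that is,
$\bar y=\bar x_t+\lambda(\zeta-\bar x_t)$ with $\zeta\in\Gamma$, $\lambda\ge1$. Put
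$b=|\zeta-\bar x_t|$, so that $b\ge(r+|\zeta-z|)/3$. The Jacobian of
$(t,\zeta,\lambda)\mapsto\bar y$ is at most
$$\lambda^{n-1}|\p_t\bar x_t|\,\dist(\bar x_t,\zeta+T_\zeta\Gamma)
\le C\lambda^{n-1}r(r+b^2).$$
So the change is at most
\begin{align*}
C\int dt\int_\Gamma\int_1^\infty
\frac{\lambda^{n-1}r(r+b^2)}{(\rho+\lambda b)^{n+s}}\,d\lambda\,d\zeta
&\le C\rho^{-s}\int dt\int_\Gamma\frac{r(r+b^2)}{b^n}\,d\zeta\\
&\le C\Delta\rho^{-s}(1+r|\log r|).
\end{align*}
Since $\rho^{-s}=Cr^{-s/2}$, the lemma follows.
\end{proof}

We write $\vp'=\vp(p')$, and similarly for other functions. Set
$$\kappa=|p-p'|^{-n-s},\qquad d\nu=r^{-s/2}d\mu,\qquad
\cD(\vp)=\iint_{\rm close}(\vp-\vp')^2\kappa\,d\mu d\mu'.$$
Fix a Lipschitz function $\eta:P\to[0,1]$ that vanishes outside $P'$ and equals
$1$ near $(z_0,0)$. For $0<\sigma\le\eps$ and $0\le l\le\sigma$ put
$$\vp_l=\tfrac12(\sigma\eta-l-d)_+.$$

\begin{lem}\label{cacc}{\bf Energy inequality}

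With $C$ independent of $\sigma$ and $l$,
$$\cD(\vp_l)+\int\vp_l\,d\mu\le C\sigma^2\,\nu(\{\vp_l>0\}).$$
\end{lem}

\begin{proof}
{\it Step 1: the energy of a graph.} For close $p,p'$ and $|t|,|t'|\le1$, the
kernel in coordinates is
$$\cK(t,t')=\frac{J(p,t)J(p',t')}{|\Phi(z,w)-\Phi(z',w')|^{n+s}},\qquad
w=re^{it},\quad w'=r'e^{it'}.$$
We have $\cK\le C\kappa$. If $g$ satisfies \eqref{lip}, then also
$\cK(g,g')\ge c\kappa$. Let a dot denote $\p_t+\p_{t'}$. We claim that
\begin{equation}\label{dots}
|\dot\cK|+|\ddot\cK|\le C(r+r')\kappa.
\end{equation}
The angular derivatives of $J(p,\cdot)$ are $O(r)$. The squared distance equals
$$|z-z'|^2+r^2+r'^2+2(z-z')\cdot\sum_i\big(w_ie_i(z)-w_i'e_i(z')\big)
-2\sum_{i,j}w_iw_j'\,e_i(z)\cdot e_j(z').$$
The products $(z-z')\cdot e_i$ are $O(|z-z'|^2)$. The $2\times2$ matrix
$e_i(z)\cdot e_j(z')$ is the identity, plus an antisymmetric matrix, plus
$O(|z-z'|^2)$. The first two parts give terms that are invariant under a
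simultaneous rotation of $w$ and $w'$. This proves \eqref{dots}.

For $g$ with values in $[-3\eps,3\eps]$ define
$$\cG(g)=\iint_{\rm close}G(g,g')\,d\mu d\mu',\qquad
G(a,b)=\int_b^a\!\!\int_b^t\cK(t,t')\,dt'dt.$$
This is twice the integral of $K'$ over the pairs with $x\in\{\theta<g\}$,
$y\in\{\theta>g\}$ and $\theta(y)<\theta(x)$. It is finite under \eqref{lip},
because then $rr'G\le C|p-p'|^2\kappa$.

Let $\vp=\vp_l$, which satisfies \eqref{lip}. Suppose that $g$ satisfies
\eqref{lip} and that $g$, $g-\vp$ take values in $[-3\eps,3\eps]$. For
$A=\{g-\vp<\theta<g\}$ we have
\begin{equation}\label{calib}
\begin{split}
L'(A,\{\theta>g\})&-L'(A,\{\theta<g-\vp\})=\cG(g)-\cG(g-\vp)\\
&+\int_A\text{p.v.}\!\int\sign(\theta(y)-\theta(x))K'\,dydx.
\end{split}
\end{equation}
To see this, note that for a characteristic function $\chi$ the difference
$$|\chi(x)-\chi(y)|-\sign(\theta(y)-\theta(x))\,(\chi(x)-\chi(y))$$
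equals $2$ when $\chi$ is $1$ at the point of larger angle and $0$ at the other,
and vanishes a.e.\ otherwise. Apply this to the subgraphs of $g$ and $g-\vp$,
subtract, and integrate against $K'/2$ truncated near the diagonal. Lemma
\ref{shadow} and the finiteness of $\cG$ allow us to remove the truncation,
provided one term on the left of \eqref{calib} is finite. In both applications
below, this is ensured by Proposition \ref{subsol}.

\medskip

{\it Step 2: minimality.} Where $\vp>0$ we have $d<\sigma$ and $\vp\le\sigma/2$.
Therefore
$$A_1=\{g_1-\vp<\theta<g_1\}\subset E,\qquad
A_2=\{g_2<\theta<g_2+\vp\}\subset\cC F.$$
Over $P$ we have $E\subset\{\theta<g_1\}$. So \eqref{sub} gives
\begin{align*}
L'(A_1,\{\theta>g_1\})-L'(A_1,\{\theta<g_1-\vp\})
&\le L''(A_1,E)-L''(A_1,\cC E)\\
&\le L''(A_1,F)-L''(A_1,\cC F)-2L(A_1,Z).
\end{align*}
By \eqref{calib} and the choice of $Z$,
$$\cG(g_1)-\cG(g_1-\vp)+\int_{A_1}f\,dx\le-c\int\vp\,d\mu.$$
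Similarly, $\cC F\subset\{\theta>g_2\}$ over $P$, and Proposition \ref{subsol} for
$A_2\subset\cC F$ gives
$$\cG(g_2+\vp)-\cG(g_2)+\int_{A_2}f\,dx\ge0.$$
The set $A_2$ is obtained from $A_1$ by adding $v=d+\vp$ to the angle. We subtract
the two inequalities and use Lemma \ref{shadow}:
\begin{equation}\label{four}
c\int\vp\,d\mu\le\cG(g_2+\vp)-\cG(g_2)-\cG(g_1)+\cG(g_1-\vp)+C\int\vp v\,d\nu.
\end{equation}

\medskip

{\it Step 3: linearization.} For fixed $p,p'$, the alternating sum of the four
values of $G$ is the average over $\lambda_1,\lambda_2\in[0,1]$ of
$$D^2G(a,b)[(\vp,\vp'),(v,v')],$$
where $(a,b)=(g,g')$ and $g=g_1-\vp+\lambda_1\vp+\lambda_2v$. These functions $g$
satisfy \eqref{lip}. Since $G_{ab}=-\cK(a,b)$, the second differential equals
$$\cK(a,b)(\vp-\vp')(v-v')+\dot G_a\,(\vp v-\vp'v')+\ddot G\,\vp'v'.$$
The functions $\dot G$, $\ddot G$ are given by the formula for $G$, with
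$\dot\cK$, $\ddot\cK$ in place of $\cK$. By \eqref{dots} and \eqref{lip},
$$|\dot G_a|\le C|p-p'|\kappa,\qquad r|\ddot G|\le C|p-p'|^2\kappa.$$
Since $\int|p-p'|^2\kappa\,dp\le C$, the term with $\ddot G$ contributes at most
$C\int\vp v\,d\mu$.

Now $v=\sigma\eta-l-\vp+e$, where $e\ge0$ and $e\vp=0$. Hence $\vp v\le\sigma^2$,
and
\begin{align*}
(\vp-\vp')(v-v')&\le-(\vp-\vp')^2+C\sigma|p-p'|\,|\vp-\vp'|,\\
|\vp v-\vp'v'|&\le C\sigma|\vp-\vp'|+C\sigma^2|p-p'|.
\end{align*}
By Young's inequality, the first two terms of the second differential add up to
at most
$$-c\kappa(\vp-\vp')^2+C\sigma^2|p-p'|^2\kappa\,\chi_{\{\vp+\vp'>0\}}.$$
We insert this in \eqref{four} and use $\mu\le\nu$.
\end{proof}

The last ingredient combines a Hardy inequality, proved by averaging in the
manner of \cite{D}, with the measure argument of \cite{SV2}.

\begin{lem}\label{sob}
If $\vp\ge0$ is bounded and vanishes outside $P'$, then
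$$\int\vp^2d\nu\le C\,\nu(\{\vp>0\})^{\frac s{2n}}\,\cD(\vp).$$
\end{lem}

\begin{proof}
For $p\in P'$ let $Q(p)=\{|z'-z|<r,\ \lambda r<r'<2\lambda r\}$, with $\lambda$ a
large universal constant. If $P'$ is small, all points of $Q(p)$ are close to
$p$. Average $\vp^2\le2\vp'^2+2(\vp-\vp')^2$ over $Q(p)$ with respect to $dp'$,
and integrate against $r^{-s}d\mu$. By Fubini's theorem,
$$\int\vp^2r^{-s}d\mu\le C_2\lambda^{s-2}\int\vp^2r^{-s}d\mu+C(\lambda)\cD(\vp),$$
with $C_2$ universal. For large $\lambda$ we obtain
\begin{equation}\label{hardy}
\int\vp^2r^{-s}d\mu\le C\cD(\vp).
\end{equation}

Next let $\rho=C\mu(\{\vp>0\})^{1/n}$, with $C$ large. If $p\in P'$ and
$r\ge\rho$, the box $\{|z'-z|<\rho,\ r<r'<r+\rho\}$ consists of points close to
$p$. Its $\mu$-measure is at least $c\rho^n$, so $\vp$ vanishes on half of it.
Therefore
\begin{equation}\label{fk}
\int_{\{r\ge\rho\}}\vp^2d\mu\le C\rho^s\cD(\vp).
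\end{equation}
Using \eqref{hardy} for $r<\rho$ and \eqref{fk} for $r\ge\rho$, we get
$\int\vp^2d\nu\le C\rho^{s/2}\cD(\vp)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hopf}]
Let $\nu_l=\nu(\{\vp_l>0\})$. If $l<l'$, then $\vp_l\ge(l'-l)/2$ on
$\{\vp_{l'}>0\}$. By Lemmas \ref{cacc} and \ref{sob},
$$(l'-l)^2\,\nu_{l'}\le C\sigma^2\,\nu_l^{1+\frac s{2n}}.$$
Lemma \ref{cacc} with $l=0$ also gives $\mu(\{\vp_{\sigma/4}>0\})\le C\sigma$, so
$\nu_{\sigma/4}\to0$ as $\sigma\to0$. For $l_j=\sigma/2-2^{-j}\sigma/4$ we have
$\nu_{l_{j+1}}\le C4^j\nu_{l_j}^{1+s/(2n)}$. If $\sigma$ is small, it follows that
$\nu_{l_j}\to0$. Thus $d\ge\sigma/2$ near $(z_0,0)$.

Consequently $F\setminus E$ has measure at least $c\sigma\rho^n$ in
$D_\rho(z_0)\cap\{|\theta|<\pi\}$ for small $\rho$. But by \eqref{dens}, $\cC E$
has density zero in $\{-\pi<\theta<0\}$ and $F$ has density zero in
$\{0<\theta<\pi\}$. This is a contradiction.
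\end{proof}

\begin{proof}[Proof of Theorem \ref{smp}]
We repeat the argument in Cartesian coordinates, where it is simpler. If the
claim fails, there is a compact set $Z\subset V(x)\cap(F\setminus E)$ of positive
measure with $x\notin Z$. The two boundaries are tangent at $x$. Choose a small
cylinder $P\times I\subset\R^{n-1}\times\R$ centered at $x$, disjoint from $Z$ and
from all of whose points $Z$ is visible. We arrange that in it
$E=\{t<g_1(p)\}$ and $F=\{t<g_2(p)\}$, with $g_i$ Lipschitz and with values in the
middle third of $I$.

Replace $\theta$ by $t$, let $\mu=\nu$ be Lebesgue measure on $P$, and let $K'$ be
the restriction of $K$ to pairs in the cylinder. All pairs $p,p'$ now count as
close. Let $P'$ be a much smaller concentric ball, and let $\eta=1$ near its
center.

On $P'\times\frac12I$ the function $f$ is bounded and Lipschitz in $t$. Indeed, a
ball of fixed radius around the point contributes zero by symmetry. The rest is
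estimated as in Lemma \ref{shadow}, now with $\rho$ and $b$ bounded below.

For small $\sigma$ the proof of Lemma \ref{cacc} applies, with $\dot G=0$ because
$\cK$ depends on $t,t'$ only through $t-t'$. The argument for \eqref{fk}, with
balls of radius $\rho=C|\{\vp>0\}|^{1/(n-1)}$, gives
$\int\vp^2\le C\rho^{1+s}\cD(\vp)$. This replaces Lemma \ref{sob}. The same
iteration shows that $g_2-g_1\ge\sigma/2$ near the center of $P$, which
contradicts $x\in\p E\cap\p F$.
\end{proof}

\section{\bf Points with several sheets}

It remains to identify $T$ where the sheets coincide. We will see that the
shadow must then be part of $T$, and so it cannot depend on the point from which
it is cast.

\begin{thm}\label{many}
If $k=k(z_0)\ge1$, then (ii) of Theorem \ref{main} holds near $z_0$.
\end{thm}

\begin{proof}
We use the notation introduced before Theorem \ref{hopf}. That theorem gives a
point of $\p E\cap\p F$ over $(z_0,r)$, with $r$ small and $|\theta|\le\eps$. It
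is regular for both sets by Lemma \ref{graph}. By \eqref{vis2} it sees all points
near $z_0$ with $|\theta|\le1$. Hence Theorem \ref{smp} gives $g_1=g_2=:g$ on a
smaller patch. Let $\cM$ be the graph of $g$ over this patch, and $\bar\cM$ its
projection. Applying Theorem \ref{smp} again, we get
\begin{equation}\label{skip}
U\notin\{1,\dots,k\}\quad\text{a.e.\ in }V(x),\ \text{ for every }x\in\cM.
\end{equation}

Let $x=(z,r,g(z,r))\in\cM$ be close to $z_0$, and let $|\bar y-z|<r/2$. The
function $\operatorname{Re}(e^{-i\theta(x)}w)$ is strictly decreasing along
$[\bar x,\bar y]$, so it changes sign at most once. Thus the visible lift $y$
satisfies $|\theta(y)-\theta(x)|<3\pi/2$, and so $|\theta(y)|<2\pi-\eps$. In this
range $0\le U\le k+1$, because
$$\{U\le-1\}=\tau^{-1}E\subset\{\theta\le\eps-2\pi\},\qquad
\{U>k+1\}=\tau\,\cC F\subset\{\theta\ge2\pi-\eps\}.$$
Together with \eqref{skip} and $E\subset\{\theta<g\}\subset F$, this shows that
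$$U=(k+1)\chi_{\{\theta>g\}}\quad\text{a.e.\ in }V(x)\cap D_{r/2}(z).$$

The segment $[\bar x,z]$ is normal to $\Gamma$ and meets it only at $z$. So in a
neighborhood of $z$, whose size is locally uniform in $x$, the shadow $S_x$ is a
smooth embedded hypersurface with boundary $\Gamma$. There $V(x)$ is the region
between two consecutive lifts of $S_x$, at angles close to $\theta(x)\pm\pi$.
Across the upper one $U$ drops from $k+1$ to $1$, since $U\circ\tau=U+1$. Hence,
in this neighborhood, $T$ consists of $\bar\cM$ with multiplicity $k+1$ and of
$S_x$ with multiplicity $k$. The normals point towards increasing and decreasing
$\theta$ respectively.

In particular $S_x$ coincides near $z(x)$ with the set
$S=\spt T\setminus\bar\cM$, which does not depend on $x$. Fix $x_0\in\cM$ with
$z(x_0)=z_0$. For all $x\in\cM$ near $x_0$ we have $S_x=S$ in a fixed
neighborhood of $z_0$. Since $S_x$ is a piece of a cone with vertex $\bar x$,
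$$\bar x\in\zeta+T_\zeta S\qquad
\text{for all $x\in\cM$ near $x_0$ and all $\zeta\in\Gamma$ near $z_0$.}$$
An open piece of a hypersurface lies in at most one hyperplane. So all the
$\zeta+T_\zeta S$ are the same hyperplane $\Pi$. Thus $\Gamma$ and $S=S_{x_0}$ lie
in $\Pi$ near $z_0$. Finally, every $x\in\cM$ close to $z_0$ satisfies
$\bar x\in z(x)+T_{z(x)}S=\Pi$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} b), c)]
Part c) follows from Theorems \ref{cone}, \ref{one} and \ref{many}.

Let $\Sigma$ be the projection of the set of non-regular points of $\p E$. Since
$U$ is locally bounded, a small ball in $X$ meets only finitely many of the
boundaries $\p(\tau^jE)$. By Theorem \ref{known}, $\Sigma$ is closed in
$\R^n\setminus\Gamma$ and has dimension at most $n-3$. By c) it does not
accumulate at $\Gamma$, and by a) it is bounded. So it is compact.

Over a point outside $\Gamma\cup\Sigma$ all these boundaries are regular. By
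Theorem \ref{smp}, those that pass through the same point coincide near it. This
proves b).
\end{proof}

\begin{proof}[Proof of Corollary \ref{mod2}]
Let $O$ be the convex domain. The hypersurface $\Gamma$ of the sphere $\p O$
bounds a region of $\p O$. We take this region as $T_0$, oriented by the outer
normal, and we orient $\Gamma$ accordingly. Section 3 applies without change
modulo two, with absolute values replaced by parities. So both problems have
minimizers, and all of them have $u=0$ outside $O$.

For such $u$, put $u=\chi_{T_0}$ on $\p O$. If the segment from $x$ to $y$ meets
$\overline O$ in $[x^*,y^*]$, then
$$N_T(x,y)=u(y^*)-u(x^*),$$
and otherwise $N_T=0$. Hence the two energies agree when $u$ takes values in
$\{0,1\}$, and truncating $u$ to $[0,1]$ does not increase $\cJ_\Omega$. Every
minimizer modulo two is therefore a minimizer, and Theorem \ref{main} applies.
Case (ii) is impossible, since $\spt T\subset\overline O$ and $O$ is strictly
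convex.
\end{proof}

\end{document}
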